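\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cx}{\le_{\mathrm{cx}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Law}{Law}

\title[Classification of Liouville fields]{Classification of Liouville fields:\\ local operators and boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Away from its insertions, the Liouville field of David--Kupiainen--Rhodes--Vargas (DKRV) is a Gibbs measure. We find all Gibbs measures of the Liouville interaction on punctured compact surfaces and on the disc, for every $\gamma\in(0,2)$, with no growth, moment or symmetry assumption.

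On a punctured compact surface, every Gibbs measure is a unique mixture of DKRV measures with momenta at most $Q$. This makes Seiberg's bound a classification theorem: the theory has no other positive local operators. We deduce a fusion rule for arbitrary insertions.

On the disc, the extremal Gibbs measures form an infinite-dimensional family. We show that they are in order-preserving bijection with the solutions of the deterministic equation $\Delta u=(1-|z|^2)^{\gamma^2/2}e^{\gamma u}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Path integral}
Let $\gamma\in(0,2)$ and $Q=\frac\gamma2+\frac2\gamma$. In a local coordinate, Liouville Conformal Field Theory (LCFT) has the action
\[
S_{\mathrm L}(\phi)=\frac1{4\pi}\int|\nabla\phi|^2\,d^2z+\mu\int e^{\gamma\phi}\,d^2z .
\]
Changing $\mu>0$ only shifts $\phi$ by a constant, and we take $\mu=\frac1{2\pi\gamma}$. A \emph{field} on a Riemann surface is a distribution in each chart, transforming as $\phi\mapsto\phi\circ\psi+Q\log|\psi'|$. Harmonicity of a field does not depend on the chart. Neither does the Gaussian Multiplicative Chaos (GMC) measure
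\[
M=M_\phi=\lim_{\eps\to0}\eps^{\gamma^2/2}e^{\gamma\phi_\eps(z)}d^2z,
\]
where $\phi_\eps$ is the circle average.

By a \emph{domain} we mean a relatively compact connected open set with non-empty smooth boundary. Let $X_D$ be the Gaussian Free Field (GFF) on a domain $D$ with zero boundary values. The path integral on $D$ with boundary values given by a harmonic field $h$ is
\begin{equation}\label{eq:dirichlet}
P_D^h(d\phi)=\frac1{Z(h)}\,e^{-\mu M_\phi(D)}\,\Law(h+X_D)(d\phi).
\end{equation}
Locality of the action is expressed by the Dobrushin--Lanford--Ruelle equations.

\begin{definition}
A \emph{Liouville state} on a Riemann surface $\Sigma$ is the law of a field that is locally absolutely continuous with respect to the GFF and has the following property. For every domain $D\Subset\Sigma$, the conditional law of $\phi|_D$ given $\phi|_{\Sigma\setminus\overline D}$ is $P_D^{h_D}$, where $h_D$ is the harmonic extension of $\phi|_{\partial D}$.
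\end{definition}

The basic examples come from \cite{DKRV16,DRV16,GRV19}. Let $S$ be a compact connected Riemann surface with Euler characteristic $\chi(S)$, and let $\Sigma=S\setminus\{z_1,\dots,z_k\}$ with $k\geq1$. Fix disjoint coordinate discs $\{|\zeta_j|<1\}$ centred at the punctures. Fix also a smooth probability measure $f_0$ supported in a small disc of $\Sigma$, and let $X$ be the GFF on $S$ normalised by $X(f_0)=0$. Suppose that the \emph{Seiberg bounds} hold:
\[
\alpha_j<Q\ \text{ for all }j,\qquad s:=\sum_j\alpha_j-Q\chi(S)>0 .
\]
Let $u_\alpha$ be a field with $\Delta u_\alpha=2\pi sf_0$ on $\Sigma$ and $u_\alpha=\alpha_j\log\frac1{|\zeta_j|}+O(1)$ in the chart $\zeta_j$. The measure
\begin{equation}\label{eq:dkrv}
F\longmapsto\int_{\mathbb R}e^{sc}\,\E\Big[F(c+X+u_\alpha)\exp\big(-\mu e^{\gamma c}M_{X+u_\alpha}(\Sigma)\big)\Big]dc
\end{equation}
is finite and non-zero. Up to an explicit factor, its mass is the correlation function $\langle\prod_jV_{\alpha_j}(z_j)\rangle$. Once normalised, it is a Liouville state on $\Sigma$, by the Markov property of the GFF.

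\subsection{Seiberg's bound and fusion}
Seiberg \cite{Sei90} argued that the local operators of LCFT are the $V_\alpha=e^{\alpha\phi}$ with $\alpha\leq Q$ and their descendants. Rigorous work has so far tested this on particular candidates. The usual regularisation of $e^{\alpha\phi}$ vanishes for $\alpha\geq Q$ \cite{DKRV16}, and it can be renormalised at $\alpha=Q$ \cite{DKRV17}. Baverez and Wong \cite{BW18} computed the asymptotics of the four-point function when two insertions collide. They found that the momenta add up until they reach $Q$, and that beyond this value the sphere splits into two pieces, each with a $Q$-insertion.

The measures \eqref{eq:dkrv} are now very well understood. The DOZZ formula \cite{KRV20}, the conformal bootstrap \cite{GKRV24}, Segal's axioms \cite{GKRV21} and the modular functor \cite{BGKRX26} are theorems. The link with uniformised planar maps discussed in \cite{BW18} has been established for several models, see for instance \cite{HY26,OAI26}. These results concern fields given by explicit constructions. They do not say whether the same local action admits other fields, and hence other local operators.

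For the free field it does. One can add to the GFF any function harmonic on $\Sigma$, with poles or essential singularities at the punctures. Such functions correspond to the positive operators $\exp(\operatorname{Re}\sum_nt_n\partial^n\phi)$. One could also try to make new operators by shrinking infinitely many insertions, or holes with arbitrary boundary conditions, to a point. The same question arises at the boundary of the disc, where the examples studied in \cite{HRV18,ZZ01} are singled out by conformal symmetry. We answer both questions.

\subsection{Main results}
We say that laws converge \emph{locally} if the probability of each event depending on $\phi$ in a relatively compact open set converges. Let $\phi_j(T)$ be the average of $\phi$ on $\{|\zeta_j|=e^{-T}\}$, in the chart $\zeta_j$, and set
\[
\cA=\Big\{\alpha\in(-\infty,Q]^k:\ \sum_j\alpha_j>Q\chi(S)\Big\}.
\]

\begin{theorem}[Local operators]\label{thm:punct}
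Let $\Sigma=S\setminus\{z_1,\dots,z_k\}$.
\begin{enumerate}
\item For each $\alpha\in\cA$ there is exactly one Liouville state $P_\alpha$ on $\Sigma$ under which $\phi_j(T)/T\to\alpha_j$ in probability for all $j$. If all $\alpha_j<Q$, it is the normalisation of \eqref{eq:dkrv}. Otherwise it is the local limit of these measures as the momenta increase to $\alpha$.
\item Every Liouville state on $\Sigma$ equals $\int_{\cA}P_\alpha\,\pi(d\alpha)$ for a unique probability measure $\pi$.
\end{enumerate}
\end{theorem}

Nothing is assumed about the field near the punctures. The logarithmic singularities and both Seiberg bounds are forced by the local equations. In particular, we can describe what any insertion turns into when it shrinks to a point.

\begin{corollary}[Fusion]\label{cor:fusion}
Let $\eps_n\to0$.
\begin{enumerate}
\item Let $P_n$ be any Liouville state on $S\setminus\bigcup_j\{|\zeta_j|\leq\eps_n\}$. If $\phi(f_0)$ is tight from below, then a subsequence converges locally to a mixture of the $P_\alpha$.
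\item Let $P_n$ be the state of Theorem \ref{thm:punct} with momenta $\alpha_2,\dots,\alpha_k$ at $z_2,\dots,z_k$, and with any finite number of further insertions in $\{|\zeta_1|<\eps_n\}$, of momenta in $(0,Q]$. Suppose that the sum $a_n$ of these further momenta tends to $a\in(0,\infty]$, and that $\alpha=(a\wedge Q,\alpha_2,\dots,\alpha_k)\in\cA$. Then $P_n\to P_\alpha$ locally. Moreover, the field in any compact subset of $\Sigma$ is asymptotically independent of the field in $\{|\zeta_1|<\eps_n\}$.
\end{enumerate}
\end{corollary}

For two colliding insertions on the sphere, the second part is the geometric picture of \cite{BW18}, at the level of laws. It does not give the rates found there.

We now turn to the unit disc $\D$. For a continuous function $u$ on $\D$, set
\[
R(z)=1-|z|^2,\qquad V_u=R^{\gamma^2/2}e^{\gamma u},\qquad \kappa_u(z)=\E_z\Big[1\wedge\int_0^\tau V_u(\cB_t)\,dt\Big],
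\]
where $\cB$ is a Brownian motion and $\tau$ is its exit time from $\D$. The relevant classical equation is
\begin{equation}\label{eq:mf}
\Delta u=V_u\quad\text{in }\D .
\end{equation}
Since $\gamma Q=2+\frac{\gamma^2}2$, it is invariant under $u\mapsto u\circ\psi+Q\log|\psi'|$ for M\"obius automorphisms $\psi$ of $\D$. Let $D_n=\{|z|<1-2^{-n}\}$, and let $H_n$ denote harmonic extension from $\partial D_n$. We write $\preceq$ for stochastic domination.

\begin{theorem}[Boundary conditions]\label{thm:disc}
\leavevmode
\begin{enumerate}
\item For every solution $u$ of \eqref{eq:mf}, the measures $P_{D_n}^{H_nu}$ converge locally to a Liouville state $P_u$ on $\D$. Its mean $m$ satisfies $0\leq m-u\leq C\kappa_u$, where $C$ depends only on $\gamma$.
\item The map $u\mapsto P_u$ is a bijection from the solutions of \eqref{eq:mf} onto the extremal Liouville states. Every Liouville state on $\D$ is a unique mixture of the $P_u$.
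\item The bijection commutes with M\"obius maps, and $P_u\preceq P_{u'}$ if and only if $u\leq u'$.
\end{enumerate}
\end{theorem}

Thus a scalar equation describes the set of pure states exactly, at every coupling. Each continuous function on $\partial\D$ gives a solution, but solutions may also blow up on part of the boundary or have no boundary values. The largest one is
\begin{equation}\label{eq:max}
u_*=-Q\log R+\gamma^{-1}\log(4Q).
\end{equation}
It describes the pseudosphere geometry of \cite{ZZ01}. Surfaces with both punctures and a border are not treated here.

\subsection{Link with classical uniformisation}
Theorem \ref{thm:punct} is the quantum form of the Picard--Nitsche--Heins theory \cite{Nit57,Hei62}. There, an isolated singularity of a metric of curvature $-1$ is a cone or a cusp, and on a compact surface the angles determine the metric, subject only to Gauss--Bonnet. The dictionary between momenta and cone angles used in \cite{Sei90,BW18} therefore matches \emph{all} extremal states with \emph{all} such metrics. As in the classical theory, we start from a universal upper bound, proved by the maximum principle argument of Ahlfors \cite{Ahl38}.

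Gibbs measures of Euclidean fields were set up in \cite{Roc86}. For the \emph{massive} exponential interaction in the plane, monotonicity was used in \cite{Zeg84} to prove uniqueness under a regularity assumption. We know of no earlier classification in the conformal case, where uniqueness fails. Couplings of the Liouville field with the GFF were built in \cite{HZ24} on the torus, by a different method. Our use of Brownian motion to compare solutions of \eqref{eq:mf} follows the probabilistic theory of semilinear equations \cite{Dyn02}.

\subsection{Outline}
Section \ref{sec:background} collects the facts we need and explains the strategy. Section \ref{sec:apriori} contains the estimates common to both theorems. Section \ref{sec:punct} proves Theorem \ref{thm:punct} and Corollary \ref{cor:fusion}, and Section \ref{sec:disc} proves Theorem \ref{thm:disc}. The appendix derives the correlation inequalities from the lattice.

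\section{Background}\label{sec:background}

\subsection{Gaussian Free Field and Gaussian Multiplicative Chaos}
We refer to \cite{BP25} for the standard facts below. An open Riemann surface admits a holomorphic immersion $z$ into $\C$ \cite{GN67}. We fix one and use it as a coordinate, so that fields are ordinary distributions. For $\Sigma=\D$ it is the identity.

The covariance $G_D$ of $X_D$ satisfies $-\Delta G_D=2\pi\delta$. The conformal radius $R_D$ is defined by $G_D(z,y)=\log\frac{R_D(z)}{|z-y|}+o(1)$ as $y\to z$, so that $R_\D=R$. We use \eqref{eq:dirichlet} for any continuous $h$ that is \emph{admissible}, meaning that
\[
N_D(h):=\E M_{h+X_D}(D)=\int_De^{\gamma h}R_D^{\gamma^2/2}\,d^2z<\infty .
\]
This quantity is conformally invariant, and $Z(h)\geq e^{-\mu N_D(h)}$ by Jensen's inequality. Under a Liouville state, $h_D$ is almost surely admissible, by local absolute continuity. We have $h_D(z)=\phi(\nu_z)$, where $\nu_z$ is the harmonic measure of $D$ seen from $z$. If $h$ is harmonic, then $P_D^h$ is itself a Liouville state on $D$.

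The mass of a ball under the GMC of a GFF has all negative moments. For $\beta<Q$ and small $p>0$, we have, locally uniformly in $x$,
\begin{equation}\label{eq:seiberg}
\E\Big[\Big(\int_{B(x,r)}|y-x|^{-\gamma\beta}M(dy)\Big)^p\Big]\longrightarrow0\qquad(r\to0).
\end{equation}

Throughout, $m$ is the mean of $\phi$ and $\rho$ is the density of $\E M$. Under $P_D^h$ we write $\E^h$, $m^h$ and $\rho^h$. For harmonic $h$, Girsanov's theorem and Gaussian integration by parts give
\begin{equation}\label{eq:formulas}
\rho^h(z)=R_D(z)^{\gamma^2/2}e^{\gamma h(z)}\frac{Z(h+\gamma G_D(z,\cdot))}{Z(h)},\qquad m^h=h-\frac1{2\pi}G_D\rho^h .
\end{equation}
In particular, $\Delta m=\rho$ for every Liouville state with integrable field and locally finite $\E M$.

Let $(\cdot,\cdot)_\nabla=\frac1{2\pi}\int\nabla\cdot\nabla$. For $g\in C_c^\infty(D)$, set $J_g=(\phi,g)_\nabla+\gamma\mu M(g)$. Integration by parts reads $\E^h[J_gF]=\E^h[\partial_gF]$. Therefore
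\begin{equation}\label{eq:ibp}
\E^hJ_g=0,\qquad \E^h[J_g\,\phi(f)]=\int fg,\qquad \E^hJ_g^2=\|g\|_\nabla^2+\frac\gamma{2\pi}\int g^2\rho^h .
\end{equation}
All the integrands have moments, because of the weight $e^{-\mu M(D)}$.

\subsection{Correlation inequalities}
For two fields, we write $Y\cx X$ if $\E F(Y)\leq\E F(X)$ for every convex function $F$ of finitely many smooth averages. Such an inequality extends by approximation to averages against compactly supported measures of finite energy.

We write $P\preceq P'$ if $\E F\leq\E'F$ for every bounded, Lipschitz, non-decreasing function $F$ of finitely many variables $Y_i$ of the form $\phi(f)$ or $M(f)$, with $f\geq0$ smooth and compactly supported. If $F$ has Lipschitz constant $L$, then $L\sum_iY_i-F$ is also non-decreasing. So when the $Y_i$ are integrable, $P\preceq P'$ implies
\begin{equation}\label{eq:lip}
0\leq\E'F-\E F\leq L\sum_i(\E'Y_i-\E Y_i).
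\end{equation}

\begin{lemma}\label{lem:corr}
Let $h$ be continuous and admissible on $D$.
\begin{enumerate}
\item Under $P_D^h$, the finite-dimensional marginals of $\phi$ are log-concave, and $\phi-m^h\cx X_D$.
\item If $w\geq0$ is harmonic and $h+w$ is admissible, then $P_D^h\preceq P_D^{h+w}$.
\end{enumerate}
\end{lemma}

The proof is in Appendix \ref{app}.

\subsection{Main idea}
To show that two states agree, one would like to sample their boundary values $h,h'$ on a large domain and compare both with the harmonic extension of their minimum. Two things stand in the way. The boundary values could be arbitrarily wild, and the minimum of two distributions is not defined.

The first difficulty is removed by a quantum Ahlfors lemma, which bounds $m$ and $\rho$ independently of the boundary values. For the second, we bound the covariance of a pure state from above by convexity and from below by integration by parts. Strassen's theorem then couples the state to the GFF so that the difference is a \emph{function}, whose variance is controlled by $\rho$. The minimum now makes sense.

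It remains to show that the discrepancy does not reach the bulk. At depth $T$ in a puncture it has size $o(T)$, while its influence is $O(1/T)$. In the disc it is only bounded, and we follow a Brownian path to the boundary. If the path meets a finite total potential, the discrepancy tends to zero along it. If not, the nonlinearity absorbs the discrepancy.

\section{A priori estimates}\label{sec:apriori}
The letters $c,C$ denote positive constants that may change from line to line.

\subsection{A quantum Ahlfors lemma}

\begin{lemma}\label{lem:density}
Consider a Liouville state on an open set $U\subset\D$ with continuous mean $m$, such that $\phi-m\cx X_\D$ on $U$. Then $\rho\leq V_m$. If $B\Subset U$ is a round disc on which $m\leq K$, then almost everywhere in $B$,
\begin{equation}\label{eq:lower}
\rho\geq\tfrac12R_B^{\gamma^2/2}\exp\Big(\gamma m-Ce^{\gamma K}\int_BR^{\gamma^2/2}\Big),
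\end{equation}
where $C$ depends only on $\gamma$.
\end{lemma}

\begin{proof}
The convex order gives $\E[\eps^{\gamma^2/2}e^{\gamma\phi_\eps}]\leq R^{\gamma^2/2}e^{\gamma m_\eps}$. The upper bound follows from Fatou's lemma.

For the lower bound, we claim that for every admissible harmonic $h$ on $B$ and every $y\in B$,
\begin{equation}\label{eq:Z}
Z(h+\gamma G_B(y,\cdot))\geq\tfrac12e^{-CN_B(h)} .
\end{equation}
By conformal invariance we may take $B=\D$ and $y=0$. The relevant mass is then at most
\[
\sup_{|x|\leq1/2}e^{\gamma h(x)}\int_{|x|\leq1/2}|x|^{-\gamma^2}M_{X_\D}(dx)+2^{\gamma^2}M_{h+X_\D}(\D).
\]
The supremum is at most $CN_\D(h)$, since $e^{\gamma h}$ is subharmonic. The integral is almost surely finite by \eqref{eq:seiberg}, since $\gamma<Q$. The last term has mean $2^{\gamma^2}N_\D(h)$. So the mass is at most $CN_\D(h)$ with probability at least $\frac12$, which proves \eqref{eq:Z}.

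Now condition on the field outside $B$. By \eqref{eq:formulas}, \eqref{eq:Z}, the bound $Z\leq1$ and Jensen's inequality,
\[
\rho(y)=\E\rho^{h_B}(y)\geq\tfrac12R_B(y)^{\gamma^2/2}\exp\big(\gamma\E h_B(y)-C\,\E N_B(h_B)\big).
\]
Since $m$ is subharmonic, $\E h_B(y)=m(\nu_y)$ lies between $m(y)$ and $K$. Since $\Var X_\D(\nu_y)=\log(R(y)/R_B(y))$, the convex order gives
\[
R_B(y)^{\gamma^2/2}\,\E e^{\gamma h_B(y)}\leq R(y)^{\gamma^2/2}e^{\gamma K}.
\]
Integrating over $B$ bounds $\E N_B(h_B)$ and proves \eqref{eq:lower}.
\end{proof}

\begin{proposition}\label{prop:ahlfors}
There is $C=C(\gamma)$ such that, for every simply connected domain $B$ and every admissible harmonic $h$,
\begin{equation}\label{eq:ahlfors}
m^h\leq-Q\log R_B+C,\qquad\rho^h\leq CR_B^{-2}.
\end{equation}
Consequently, the bound on $\rho$ holds for every Liouville state on a neighbourhood of $\overline B$, and so does the bound on $m$ when the field is integrable.
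\end{proposition}

\begin{proof}
By conformal covariance we take $B=\D$ and work at the origin. By \eqref{eq:formulas}, $\rho^h$ is locally bounded and $m=m^h$ is continuous. Lemma \ref{lem:density} applies, so it is enough to bound $m(0)$.

Let $a=\gamma-\gamma^3/4$, which is positive since $\gamma<2$. The function
\[
F(z)=m(z)+\frac2a\log\Big(\frac14-|z|^2\Big)
\]
attains its maximum $F_0$ on $\{|z|<\frac12\}$ at some point $z_0$. Put $d=\frac14-|z_0|^2$. On $B(z_0,d/2)$ we have $\frac14-|z|^2\geq d/2$, and hence $m\leq K:=m(z_0)+\frac2a\log2$.

Let $\delta=e^{-\gamma K/2}$. Since $\gamma/a>1$, we have $\delta\leq e^{-\gamma F_0/2}d$, which is less than $d/2$ when $F_0$ is large. Apply \eqref{eq:lower} to $B(z_0,\delta)$. Near $z_0$ it gives
\[
\Delta m=\rho\geq c\,\delta^{\gamma^2/2}e^{\gamma m(z_0)}\geq c\,e^{am(z_0)}=c\,e^{aF_0}d^{-2}.
\]
On the other hand, $\Delta\log(\frac14-|z|^2)=-(\frac14-|z|^2)^{-2}$. So if $F_0$ exceeds a constant depending only on $\gamma$, then $F$ is strictly subharmonic near its maximum, which is impossible. This bounds $F_0$, and hence $m(0)$.

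The last assertion follows by conditioning on the field outside $B$.
\end{proof}

\subsection{Compactness and regular states}

\begin{lemma}\label{lem:compact}
Let $P_n$ be Liouville states on open sets $\Sigma_n$ that exhaust a connected surface $\Sigma$. Let $B\Subset\Sigma$ be a disc and let $f_0$ be a smooth probability measure supported in $B$. If either $\phi(f_0)$ or $\log M(B)$ is tight from below, then a subsequence converges locally to a Liouville state on $\Sigma$.
\end{lemma}

\begin{proof}
Take domains $B\Subset U\Subset U'\Subset D\Subset D'\Subset\Sigma$, and take $n$ large. Under any $P_{D'}^h$ with $h$ harmonic, the mean is bounded above on $\partial D$ by Proposition \ref{prop:ahlfors}, uniformly in $h$. As in the proof of Lemma \ref{lem:density}, the convex order then gives $R_D^{\gamma^2/2}\E e^{\gamma h_D}\leq CR_{D'}^{\gamma^2/2}$ on $D$. Hence $\E_nN_D(h_D)\leq C$.

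On the event $\{N_D(h_D)\leq K\}$ we have
\begin{equation}\label{eq:dom}
P_D^{h_D}\leq e^{\mu K}\Law(h_D+X_D),\qquad \sup_{U'}h_D\leq C_K .
\end{equation}
If $\sup_Bh_D$ is very negative, the first inequality shows that both $\phi(f_0)$ and $\log M(B)$ are very negative with high conditional probability. So the hypothesis implies that $\sup_Bh_D$ is tight from below. By Harnack's inequality, $\sup|h_D|$ is then tight on a neighbourhood of $\overline U$.

The Cameron--Martin theorem and \eqref{eq:dom} now show that the laws of $\phi|_U$ are uniformly absolutely continuous with respect to that of $X_D|_U$. By the Dunford--Pettis theorem and a diagonal argument, a subsequence converges locally. The defining equations of a Liouville state can be tested on bounded measurable functions of the field in relatively compact sets, so they pass to the limit.
\end{proof}

From now on, $\Sigma$ is $\D$ or a punctured compact surface. We treat the two cases together with the following notation.
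\begin{itemize}
\item On $\D$, let $X=X_\D$ and $\phi^\circ=\phi$.
\item On $S\setminus\{z_1,\dots,z_k\}$, let $X$ be as in \eqref{eq:dkrv} and $\phi^\circ=\phi-\phi(f_0)$.
\end{itemize}
In both cases $G$ is the covariance of $X$.

\begin{definition}
A Liouville state is \emph{regular} if its finite-dimensional marginals are log-concave and $\phi^\circ-\E\phi^\circ\cx X$.
\end{definition}

A regular state has a mean $m$. It is continuous, because $\Delta m=\rho$ is locally bounded.

By Lemma \ref{lem:corr} and the Markov property of the GFF, the measures $P_D^h$ have the two properties in this definition, once $D$ contains the support of $f_0$. Weak limits of log-concave laws are log-concave, and their moments converge \cite{Bor74}. So both properties pass to local limits, and the means converge.

\begin{lemma}\label{lem:decomp}
Let $P$ be a Liouville state, and let $P^\omega$ be its conditional laws given the tail $\sigma$-field $\bigcap_D\sigma(\phi|_{\Sigma\setminus\overline D})$. Then almost every $P^\omega$ is a regular Liouville state.
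\end{lemma}

\begin{proof}
Take an exhaustion by domains $U_n$. By backward martingale convergence, almost surely $P_{U_n}^{h_{U_n}}(A)\to P^\omega(A)$ for all $A$ in a countable generating algebra of local events. We include the events $\{\phi(f_0)\geq-L\}$ for $L\in\mathbb N$. Lemma \ref{lem:compact} then gives a subsequential local limit. This limit is regular, and it equals $P^\omega$.
\end{proof}

\subsection{Coupling with the free field}
For a regular state, set
\[
\Psi(z)=\int_\Sigma G(z,y)^2\rho(y)\,d^2y .
\]
On $\D$, this is bounded by Proposition \ref{prop:ahlfors}. On a punctured surface it is locally bounded, because $\int_\Sigma\rho<\infty$. The latter is shown in Lemma \ref{lem:weights}, whose proof does not use the present subsection.

\begin{lemma}\label{lem:coupling}
For a regular state and every test function $f$,
\begin{equation}\label{eq:deficit}
0\leq\Var X(f)-\Var\phi^\circ(f)\leq\frac\gamma{2\pi}\int(Gf)^2\rho .
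\end{equation}
Moreover, $\phi$ and $X$ can be coupled so that $Y=X-(\phi^\circ-\E\phi^\circ)$ is a mean-square continuous function with $\E Y(z)^2\leq\frac\gamma{2\pi}\Psi(z)$. In this coupling, $Y(\nu)=\int Y\,d\nu$ for every compactly supported measure $\nu$ of finite energy.
\end{lemma}

\begin{proof}
The left inequality follows from the convex order. For the right one, we may assume $\int f=0$ in the punctured case, since $Gf_0=0$. Average \eqref{eq:ibp} over the boundary values and expand $\E(\phi(f)-m(f)-J_g)^2\geq0$. This gives the Cram\'er--Rao bound
\[
\Var\phi(f)\geq2\int fg-\|g\|_\nabla^2-\frac\gamma{2\pi}\int g^2\rho .
\]
It holds for $g\in C_c^\infty(\Sigma)$, and by approximation for Lipschitz $g$ with compact support. We let $g$ tend to $Gf$. On $\D$ we use $g=G_{D_n}f$. On a punctured surface we multiply $Gf$ by logarithmic cut-offs at the punctures, whose Dirichlet energy tends to zero. This proves \eqref{eq:deficit}.

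Strassen's theorem \cite{Str65} states that random vectors in convex order admit a martingale coupling. So, given test functions $f_1,\dots,f_l$, we can couple the two fields with $\E[Y(f)\mid\phi^\circ(f_1),\dots,\phi^\circ(f_l)]=0$ for $f$ in their span. For such $f$,
\[
\E Y(f)^2=\Var X(f)-\Var\phi^\circ(f)\leq\frac\gamma{2\pi}\|Gf\|^2_{L^2(\rho)} .
\]
Let $l\to\infty$ along a dense sequence. The marginals are fixed, so the couplings have a weak limit point. By Fatou's lemma it satisfies the same upper bound for all $f$.

Finally, $z\mapsto G(z,\cdot)$ is continuous with values in $L^2(\rho)$, since $\rho$ is locally bounded. So $f\mapsto Y(f)$ extends continuously to Dirac masses, and the remaining assertions follow by linearity.
\end{proof}

We will use this lemma as follows. Couple two regular states $P,P'$ to the same $X$, so that $\Xi=\phi-\phi'$ is a function. Given a domain $D$, let $h,h'$ be the harmonic extensions of $\phi,\phi'$ from $\partial D$, and set
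\begin{equation}\label{eq:min}
w(z)=\int\Xi_+\,d\nu_z,\qquad h^-=h-w .
\end{equation}
Then $h^-\leq h$ and $h^-\leq h'$. In particular $h^-$ is admissible, and by Lemma \ref{lem:corr},
\begin{equation}\label{eq:order}
P_D^{h^-}\preceq P_D^h,\qquad P_D^{h^-}\preceq P_D^{h'}.
\end{equation}
Averaging $P_D^h$ and $P_D^{h'}$ gives back $P$ and $P'$ on $D$. By \eqref{eq:formulas} and \eqref{eq:order}, we have $\rho^h\geq\rho^{h^-}$ and
\begin{equation}\label{eq:W}
W:=m^h-m^{h^-}=w-\frac1{2\pi}G_D(\rho^h-\rho^{h^-}),\qquad 0\leq W\leq w .
\end{equation}

\section{Proof of Theorem \ref{thm:punct}}\label{sec:punct}

\subsection{The momenta of a regular state}

\begin{lemma}\label{lem:weights}
For every regular state on $\Sigma$ there is $\alpha\in\cA$ such that
\begin{equation}\label{eq:gb}
\int_\Sigma\rho=2\pi\Big(\sum_j\alpha_j-Q\chi(S)\Big)
\end{equation}
and the following hold as $T\to\infty$.
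\begin{enumerate}
\item The derivative of $\E\phi_j(T)$ increases to $\alpha_j$, and $\phi_j(T)/T\to\alpha_j$ in probability.
\item Uniformly on $\{|\zeta_j|=e^{-T}\}$, we have $m=\alpha_jT+o(T)$ in the chart $\zeta_j$, and $\Psi=o(T^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work in the chart $\zeta=\zeta_j$. Proposition \ref{prop:ahlfors}, applied to the discs $B(\zeta,|\zeta|/2)$, gives $m+Q\log|\zeta|\leq C$ and $\rho\leq C|\zeta|^{-2}$ near $0$. The subharmonic function $m+Q\log|\zeta|$ is bounded above, so it extends subharmonically to $0$. Its Laplacian is a locally finite positive measure, of the form $\rho+2\pi(Q-\alpha_j)\delta_0$. Hence $\alpha_j\leq Q$, the density $\rho$ is integrable near $0$, and
\begin{equation}\label{eq:riesz}
m(\zeta)=\alpha_j\log\frac1{|\zeta|}-\frac1{2\pi}\int_{|y|<1/2}\log\frac1{|\zeta-y|}\,\rho(y)\,d^2y+(\text{harmonic near }0).
\end{equation}
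Subtracting from $m$ the field $Q\sigma$ of a smooth metric $e^{2\sigma}|dz|^2$ on $S$, and integrating the Laplacian, gives \eqref{eq:gb} by Gauss--Bonnet. Since $\rho>0$, we have $\alpha\in\cA$.

Write $\zeta=e^{-T-i\theta}$ and $y=e^{-t-i\theta'}$. Then
\[
\Big|\log\frac1{|\zeta-y|}\Big|\leq t\wedge T+C+\log^+\frac1{|(t-T)+i(\theta-\theta')|},\qquad|\theta-\theta'|\leq\pi .
\]
In the coordinates $(t,\theta')$, the measure $\E M$ is finite and has bounded density. By dominated convergence, $\int(t\wedge T)^p\,d\E M=o(T^p)$ for $p=1,2$. Since $|G|$ is bounded by a constant plus the logarithmic kernel, this proves (2).

The first claim of (1) follows by averaging \eqref{eq:riesz} over circles. The second holds because the convex order gives $\Var(\phi_j(T)-\phi_j(1))\leq T+C$.
\end{proof}

\subsection{Comparison and uniqueness}
We write $P\preceq_MP'$ for domination tested only on functions of $M$.

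\begin{proposition}\label{prop:compare}
Let $P,P'$ be regular states with momenta $\alpha,\alpha'$. If $\alpha_j\leq\alpha_j'$ for all $j$, then $P\preceq_MP'$. If $\alpha=\alpha'$, then $P=P'$.
\end{proposition}

\begin{proof}
Use the construction \eqref{eq:min} on $D=S\setminus\bigcup_j\{|\zeta_j|\leq e^{-T}\}$. We have
\[
\Xi=(m-m')+(Y'-Y)+(\phi-m)(f_0)-(\phi'-m')(f_0).
\]
By Lemmas \ref{lem:coupling} and \ref{lem:weights}, $\E\Xi_+=o(T)$ uniformly on $\partial D$. Hence $\E w(z_0)=o(T)$ for any fixed $z_0\in\Sigma$.

The function $G(z_0,\cdot)-\frac1k\sum_jG(z_j,\cdot)$ has the same Laplacian in $D$ as $G_D(z_0,\cdot)$, and it equals $-T/k+O(1)$ on $\partial D$. By the maximum principle, $G_D(z_0,\cdot)\geq T/k-C_K$ on any compact set $K\subset\Sigma$. Since $W(z_0)\geq0$, equation \eqref{eq:W} gives
\[
\E\int_K(\rho^h-\rho^{h^-})\leq\frac{2\pi\,\E w(z_0)}{T/k-C_K}\longrightarrow0 .
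\]
Let $F$ be a bounded, Lipschitz, non-decreasing function of finitely many $M(f)$. By \eqref{eq:lip} and \eqref{eq:order},
\[
\E_PF=\E[\E^hF]=\E[\E^{h^-}F]+o(1)\leq\E[\E^{h'}F]+o(1)=\E_{P'}F+o(1).
\]
This proves the first claim.

If $\alpha=\alpha'$, it follows that $M$ has the same law under $P$ and $P'$. By \cite[Theorem 1.1]{BSS23}, a Dirichlet GFF plus a random continuous function is almost surely a measurable function of its GMC measure. On each coordinate disc, $\frac12(P+P')$ is absolutely continuous with respect to such a field. So $\phi$ is the same function of $M$ under both laws, and $P=P'$.
\end{proof}

\subsection{Existence and conclusion}
Suppose first that $\alpha\in\cA$ and all $\alpha_j<Q$. Under \eqref{eq:dkrv} we have $\phi_j(T)/T\to\alpha_j$ almost surely, because the circle averages of $X$ form a Brownian motion up to a bounded term. By Lemmas \ref{lem:decomp} and \ref{lem:weights}, almost all tail components are regular with momenta $\alpha$. By Proposition \ref{prop:compare} they coincide. So the normalisation $P_\alpha$ of \eqref{eq:dkrv} is regular.

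For general $\alpha\in\cA$, take $\alpha^{(n)}\in\cA$ increasing to $\alpha$, with all entries less than $Q$. The states $P_{\alpha^{(n)}}$ increase for $\preceq_M$, so Lemma \ref{lem:compact} applies. Let $P$ be a subsequential limit. It is regular, with some momenta $\alpha'$.

The slopes of $\E\phi_j(T)$ under $P_{\alpha^{(n)}}$ are at most $\alpha_j$, and the means converge. Hence $\alpha'_j\leq\alpha_j$. On the other hand, $P_{\alpha^{(n)}}\preceq_MP$, so \eqref{eq:gb} gives $\sum_j\alpha'_j\geq\sum_j\alpha_j^{(n)}$ for all $n$. Therefore $\alpha'=\alpha$. By Proposition \ref{prop:compare} the whole sequence converges, and we call the limit $P_\alpha$.

The regular states are thus exactly the $P_\alpha$ with $\alpha\in\cA$. By Lemma \ref{lem:decomp}, every Liouville state is a mixture of them. The mixing measure is the law of the limit in probability of $(\phi_j(T)/T)_j$, so it is unique. This also gives the uniqueness in part (1). \qed

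\subsection{Proof of Corollary \ref{cor:fusion}}
Part (1) follows from Lemma \ref{lem:compact} and Theorem \ref{thm:punct}.

For part (2), choose $b\in\cA$ with $0<b_1<a\wedge Q$ and $b_j<\alpha_j$ for $j\geq2$. Define $P_n'$ from $P_n$ by replacing $\alpha_j$ with $b_j$ for $j\geq2$, and by multiplying the momenta in the cluster by $b_1/a_n$. For large $n$, Proposition \ref{prop:compare} on the surface punctured at all the insertions gives $P_n'\preceq_MP_n$.

We claim that the law of $M$ under $P_n'$ converges to its law under $P_b$. In \eqref{eq:dkrv}, the corresponding shifts $u_n$ converge to $u_b$ uniformly away from $z_1$. Near $z_1$ we have
\[
e^{\gamma u_n}\leq C\prod_i|\zeta_1-x_i|^{-\gamma b_1\lambda_i},
\]
where the $x_i$ are the points of the cluster, $\lambda_i>0$ and $\sum_i\lambda_i=1$. Apply H\"older's inequality first to the chaos integral and then to the expectation. By \eqref{eq:seiberg}, the mass $M_{X+u_n}(|\zeta_1|<r)$ is small in probability as $r\to0$, uniformly in large $n$. The negative moments of the total mass are uniformly bounded. The claim follows from \eqref{eq:dkrv}.

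Hence Lemma \ref{lem:compact} applies to $P_n$. Any limit point $P$ is a regular state on $\Sigma$ with $P_b\preceq_MP$. Call its momenta $\alpha'$. Under $P_n$, the slope of $\E\phi_1(T)$ outside the cluster is at most $a_n$, by \eqref{eq:riesz} at each insertion. So $\alpha_1'\leq a\wedge Q$, and likewise $\alpha_j'\leq\alpha_j$ for $j\geq2$. By \eqref{eq:gb}, $\sum_j\alpha_j'\geq\sum_jb_j$. Letting $b$ tend to $\alpha$ gives $P=P_\alpha$.

Finally, let $E_n$ be events depending on the field in $\{|\zeta_1|<\eps_n\}$, with $P_n(E_n)\geq c>0$. The conditioned laws $P_n(\cdot\mid E_n)$ are Liouville states outside the cluster disc and the other punctures. Each of their limit points is a Liouville state bounded by $P_\alpha/c$, and so equals $P_\alpha$ by extremality. Therefore
\[
\sup_E|P_n(A\cap E)-P_n(A)P_n(E)|\to0
\]
for every local event $A$, where $E$ ranges over the events depending on the field in $\{|\zeta_1|<\eps_n\}$. \qed

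\section{Proof of Theorem \ref{thm:disc}}\label{sec:disc}
We first record the form that Section \ref{sec:apriori} takes on the disc. For every regular state on $\D$,
\begin{equation}\label{eq:twosided}
cV_m\leq\rho\leq V_m\leq CR^{-2},
\end{equation}
with constants depending only on $\gamma$. Indeed, Proposition \ref{prop:ahlfors} gives $m\leq-Q\log R+C$, and we apply Lemma \ref{lem:density} to the discs $B(z,R(z)/8)$.

For $z\in D_{n-1}$ we have $B(z,R(z)/4)\subset D_n$. So the same argument shows that, under any $P_{D_n}^h$ with $h$ harmonic, \eqref{eq:twosided} holds on $D_{n-1}$. The bound $\rho\leq V_m$ holds on all of $D_n$.

Every solution of \eqref{eq:mf} is at most $u_*$, defined in \eqref{eq:max}. To see this, compare it on $\{|z|<r\}$ with the supersolution $-Q\log(r^2-|z|^2)+\gamma^{-1}\log(4Qr^2)$, and let $r\to1$. In particular, $V_u\leq CR^{-2}$.

Note also that if $u-u'$ is bounded, then $V_u,V_{u'}$ are comparable, and so are $\kappa_u,\kappa_{u'}$.

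\subsection{Potential theory}

\begin{lemma}\label{lem:pot}
Let $u$ be continuous with $V_u\leq CR^{-2}$. Write $V=V_u$, $\kappa=\kappa_u$ and
\[
b_u(z)=\kappa(z)+\Big(\int G(z,y)^2V(y)\,d^2y\Big)^{1/2}.
\]
\begin{enumerate}
\item If $v$ is continuous on $\overline{D_n}$, vanishes on $\partial D_n$, and satisfies $|v|\leq C_0$ and $|\Delta v|\leq C_0V$, then $|v|\leq2C_0\kappa$.
\item The function $b_u$ is bounded, and for each $\eps>0$ we have $b_u\leq\eps+C_\eps\kappa^{1/4}$.
\item Let $W_n\geq0$ be continuous on $D_n$. Suppose that $W_n\leq C_0H_nb_u$, and that $\Delta W_n\geq c_0VW_n^4$ on $D_{n-1}$. Then $W_n\to0$ pointwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I_t=\int_0^tV(\cB_s)\,ds$, and let $\tau_n$ be the exit time from $D_n$.

(1) Apply Dynkin's formula, stopped at $\tau_n$ or when $I$ reaches $1$, whichever comes first. This gives $|v(z)|\leq C_0\P_z(I_\tau\geq1)+\frac12C_0\E_z[1\wedge I_\tau]$.

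(2) By M\"obius invariance we may take $z=0$. The integral $\int_\D\log^2|y|\,R(y)^{-2}d^2y$ is finite, so $b_u$ is bounded. For $r$ close to $1$, the region $\{|y|>r\}$ contributes at most $\eps^2$ to the integral in $b_u$.

Up to time $1$ and before leaving $\{|y|<\frac{1+r}2\}$, the process $I$ is bounded by a constant $C_r$. Hence $\kappa(0)\geq c_r\int_{|y|<r}V$. By Cauchy--Schwarz, the region $\{|y|<r\}$ contributes at most $C_r\kappa(0)^{1/2}$.

(3) We have $\kappa(\cB_{\tau_n})=\E[1\wedge(I_\tau-I_{\tau_n})\mid\mathcal F_{\tau_n}]$, where $\mathcal F$ is the Brownian filtration. By dominated convergence for conditional expectations, this tends to $1_{\{I_\tau=\infty\}}$ almost surely. By (2), $b_u(\cB_{\tau_n})\to0$ on $\{I_\tau<\infty\}$.

Fix $\eps>0$ and $z$. Let $\sigma$ be the first time that $W_n(\cB_t)\leq\eps$, or $\tau_{n-1}$ if that comes first. The functions $W_n$ are uniformly bounded, so Dynkin's formula gives $\E_zI_\sigma\leq C\eps^{-4}$. Since $W_n$ is subharmonic on $D_{n-1}$, for every $K>0$ we get
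\begin{align*}
W_n(z)&\leq\eps+C\,\P_z(I_\sigma>K)+\E_z\big[W_n(\cB_{\tau_{n-1}});\,I_{\tau_{n-1}}\leq K\big]\\
&\leq\eps+\frac C{K\eps^4}+C_0\,\E_z\big[b_u(\cB_{\tau_n});\,I_{\tau_{n-1}}\leq K\big].
\end{align*}
The last term tends to zero as $n\to\infty$. Indeed, on $\{I_\tau<\infty\}$ the integrand tends to zero, and on $\{I_\tau=\infty\}$ the constraint eventually fails. Now let $K\to\infty$ and then $\eps\to0$.
\end{proof}

Part (3) gives a comparison principle for solutions $u,u'$ of \eqref{eq:mf}:
\begin{equation}\label{eq:classical}
u\leq u'+C\kappa_{u'}\quad\Longrightarrow\quad u\leq u'.
\end{equation}
Indeed, $W=(u-u')_+$ is bounded and subharmonic, with $\Delta W\geq\gamma V_{u'}W\geq cV_{u'}W^4$. We take $W_n=W$.

\subsection{Absorption by the nonlinearity}
The next lemma shows that a gap between two means forces a gap between the two areas. For a Gaussian field this would be immediate. Here we pass through exponential moments of small order.

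\begin{lemma}\label{lem:absorb}
Let $h^-\leq h$ be admissible harmonic functions on a round disc $B$, and let $W=m^h-m^{h^-}$. Then
\[
\rho^h-\rho^{h^-}\geq c\,\rho^h\,(W\wedge1)^2,
\]
where $c$ depends only on $\gamma$.
\end{lemma}

\begin{proof}
Fix $z\in B$ and write $g=G_B(z,\cdot)$. For $\beta\in[0,\gamma]$, set
\[
\Lambda_h(\beta)=\beta h(z)+\log Z(h+\beta g)-\log Z(h).
\]
By \eqref{eq:formulas}, $\log(\rho^h(z)/\rho^{h^-}(z))=\Lambda_h(\gamma)-\Lambda_{h^-}(\gamma)$.

Let $g^\eps$ be the potential in $B$ of the uniform probability measure on $\partial B(z,\eps)$. It is continuous and increases to $g$ as $\eps\to0$. By the Cameron--Martin theorem and monotone convergence,
\[
\Lambda_h(\beta)=\lim_{\eps\to0}\Big(\log\E^he^{\beta\phi_\eps(z)}-\frac{\beta^2}2\Var(X_B)_\eps(z)\Big).
\]
This has two consequences. First, the convex order gives $\Lambda_{h^-}(\beta)\leq\beta m^{h^-}(z)$. Second, $\Lambda_h-\Lambda_{h^-}$ is non-decreasing in $\beta$. Indeed, before the limit its derivative is the difference of the means of $\phi_\eps(z)$ under $P_B^{h+\beta g^\eps}$ and $P_B^{h^-+\beta g^\eps}$, which is non-negative by Lemma \ref{lem:corr}.

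Next, $Z(h+\beta g)/Z(h)=\E^h\exp(-\mu M(e^{\gamma\beta g}-1))$. For $\beta\leq\beta_0:=\gamma\wedge\gamma^{-1}$, Jensen's inequality and \eqref{eq:formulas} give
\begin{align*}
\Lambda_h(\beta)&\geq\beta m^h(z)-\mu\int_B(e^{\gamma\beta g}-1-\gamma\beta g)\rho^h\\
&\geq\beta m^h(z)-C\beta^2\int_Bg^2e^gR_B^{-2}\ \geq\ \beta m^h(z)-C_1\beta^2 .
\end{align*}
Here we used \eqref{eq:ahlfors}, and the fact that the last integral is a finite constant, by conformal invariance.

Altogether, $\log(\rho^h(z)/\rho^{h^-}(z))\geq\beta W(z)-C_1\beta^2$ for all $\beta\leq\beta_0$. Taking $\beta=\beta_0\wedge\frac{W(z)}{2C_1}$ finishes the proof.
\end{proof}

\begin{proposition}\label{prop:unique}
Two regular states on $\D$ whose means satisfy $|m-m'|\leq C\kappa_m$ are equal.
\end{proposition}

\begin{proof}
Use the construction \eqref{eq:min} on $D=D_n$. Here $\Xi=m-m'+Y'-Y$. By Lemma \ref{lem:coupling} and \eqref{eq:twosided}, we have $\E\Xi^2\leq Cb_m^2$. So the random function $W$ of \eqref{eq:W} satisfies
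\[
\E W^2\leq C,\qquad W_n:=\E W\leq CH_nb_m .
\]
The function $W_n$ is continuous, because $0\leq\Delta W_n\leq\rho$.

Let $\eta=m^h-m$. By Lemma \ref{lem:absorb} and \eqref{eq:twosided} for $P_{D_n}^h$, on $D_{n-1}$ we have
\begin{equation}\label{eq:DW}
\Delta W_n=\E[\rho^h-\rho^{h^-}]\geq cV_m\,\E\big[e^{\gamma\eta}(W\wedge1)^2\big].
\end{equation}
We claim that $\E e^{-\gamma\eta(z)}\leq C$ for $z\in D_{n-1}$. Let $f_z$ be a smooth radial probability density on $B(z,R(z)/8)$, obtained by rescaling a fixed one. On this disc $|\Delta\eta|\leq CR(z)^{-2}$, so $|\eta(z)-\eta(f_z)|\leq C$. Moreover, $\eta(f_z)$ is a conditional expectation of $(\phi-m)(f_z)$. Jensen's inequality and the convex order therefore give
\[
\E e^{-\gamma\eta(f_z)}\leq\E e^{-\gamma X(f_z)}\leq C,
\]
which proves the claim.

Since $W\leq(W\wedge1)^{1/2}(1+W)$, H\"older's inequality gives
\[
W_n\leq\E\big[e^{\gamma\eta}(W\wedge1)^2\big]^{1/4}\,\E\big[e^{-\gamma\eta}\big]^{1/4}\,\E\big[(1+W)^2\big]^{1/2}.
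\]
Combining this with \eqref{eq:DW} yields $\Delta W_n\geq cV_mW_n^4$ on $D_{n-1}$. By Lemma \ref{lem:pot}, $W_n\to0$ pointwise and boundedly.

Let $F$ be a bounded, Lipschitz, non-decreasing function of finitely many $\phi(f)$ with $f\geq0$. By \eqref{eq:lip} and \eqref{eq:order},
\[
\E_PF=\E[\E^{h^-}F]+o(1)\leq\E_{P'}F+o(1).
\]
The hypothesis is symmetric in the two states, so equality holds. Such functions determine the law.
\end{proof}

\subsection{From solutions to states}
Let $u$ solve \eqref{eq:mf}, and let $m_n,\rho_n$ refer to $P_{D_n}^{H_nu}$. Then $m_n$ is continuous on $\overline{D_n}$ and equals $u$ on $\partial D_n$. Since $\Delta m_n=\rho_n\leq V_{m_n}$, the maximum principle gives $m_n\geq u$.

For an upper bound, let
\[
p_n=\frac1{2\pi}G_{D_n}\big(V_u1_{D_n\setminus D_{n-1}}\big).
\]
The annulus $D_n\setminus D_{n-1}$ has width $2^{-n}$, and $V_u\leq C4^n$ there. Hence $0\leq p_n\leq C$. The function $\Phi=m_n-u-p_n$ vanishes on $\partial D_n$ and satisfies $\Delta\Phi=\rho_n-V_u1_{D_{n-1}}$.

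Choose $C_0>0$ with $ce^{\gamma C_0}\geq1$, where $c$ is the constant in \eqref{eq:twosided}. On $\{\Phi>C_0\}\cap D_{n-1}$ we have $\rho_n\geq cV_{m_n}\geq V_u$. So $\Phi$ is subharmonic on $\{\Phi>C_0\}$, and this set is therefore empty.

It follows that $0\leq m_n-u\leq C$ and $|\Delta(m_n-u)|\leq CV_u$. Lemma \ref{lem:pot}(1) improves this to
\[
0\leq m_n-u\leq C\kappa_u .
\]
The variances are bounded by those of $X$, so Lemma \ref{lem:compact} applies. Every limit point is regular. Along the corresponding subsequence the means converge locally uniformly, since they and their Laplacians are locally bounded. So the limiting mean satisfies $0\leq m-u\leq C\kappa_u$. By Proposition \ref{prop:unique}, there is only one limit point $P_u$. This proves part (1) of the theorem.

If $u\leq u'$, then $P_u\preceq P_{u'}$ by Lemma \ref{lem:corr}. Conversely, if $P_u\preceq P_{u'}$, then $u\leq m\leq m'\leq u'+C\kappa_{u'}$, and \eqref{eq:classical} gives $u\leq u'$. In particular, $u\mapsto P_u$ is injective. By Proposition \ref{prop:unique}, $P_u$ is the only regular state with $|m-u|\leq C\kappa_u$, and this condition is M\"obius covariant. This proves part (3).

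\subsection{From states to solutions}
Let $P$ be regular. By \eqref{eq:twosided}, $m$ is a supersolution of \eqref{eq:mf} and $m-C_0$ is a subsolution. Let $u_n$ solve \eqref{eq:mf} in $D_n$ with boundary values $m$. Then $m-C_0\leq u_n\leq m$, and $u_n$ decreases to a solution $u$ on $\D$. Since $|\Delta(m-u_n)|\leq V_m$, Lemma \ref{lem:pot}(1) gives $0\leq m-u\leq C\kappa_m$. Hence $P=P_u$, by Proposition \ref{prop:unique}.

The regular states are therefore exactly the $P_u$. By Lemma \ref{lem:decomp}, every Liouville state is a mixture of them.

It remains to show that $P_u$ is tail trivial. Write its tail components as $P^\omega=P_{u^\omega}$, with means $m^\omega$ and densities $\rho^\omega$. Then $\E m^\omega=m$ and $\E\rho^\omega=\rho$. Apply \eqref{eq:deficit} to $P_u$ and to each $P^\omega$. This gives
\[
\Var m^\omega(f)=\Var_{P_u}\phi(f)-\E\Var_{P^\omega}\phi(f)\leq\frac\gamma{2\pi}\int(Gf)^2\rho .
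\]
Letting $f$ tend to a Dirac mass, we get $\E(m^\omega-m)^2\leq Cb_u^2$.

By \eqref{eq:twosided} we also have $\E V_{u^\omega}\leq C\E\rho^\omega\leq CV_u$. Since $x\mapsto1\wedge x$ is concave, it follows that $\E\kappa_{u^\omega}\leq C\kappa_u$. Together with part (1), these bounds give
\[
W:=\E|u^\omega-u|\leq Cb_u,\qquad\E|u^\omega-u|^2\leq C .
\]
The function $W$ is continuous, by Harnack's inequality and dominated convergence. Kato's inequality gives
\[
\Delta|u^\omega-u|\geq|V_{u^\omega}-V_u|\geq cV_u\big(|u^\omega-u|\wedge1\big).
\]
Taking expectations and using Cauchy--Schwarz, we obtain $\Delta W\geq cV_uW^2\geq cV_uW^4$. By Lemma \ref{lem:pot}(3), $W=0$. So $P^\omega=P_u$ almost surely, and $P_u$ is tail trivial.

Consequently, under $P_u$, the measures $P_{D_n}^{h_{D_n}}$ converge almost surely to $P_u$. Thus $u$ can be recovered from a sample $\phi$ by a single measurable map that works for all $u$. The mixing measure of any Liouville state is therefore unique, and the $P_u$ are exactly the extremal states. This proves part (2). \qed

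\appendix
\section{Proof of Lemma \ref{lem:corr}}\label{app}
Let $0\leq\theta\leq1$ be continuous with compact support in $D$. Define $P^{h,\theta}$ as in \eqref{eq:dirichlet}, with $M(\theta)$ in place of $M(D)$. As $\theta\uparrow1$, these measures converge to $P_D^h$ in total variation, and their densities with respect to $\Law(h+X_D)$ are uniformly bounded. So it is enough to treat $P^{h,\theta}$.

Pull back the lattice $\eps\mathbb Z^2$ by the immersion $z$, and cut each square along a diagonal. Let $X^\eps$ be the orthogonal projection of $X_D$ on the piecewise affine functions in $H^1_0(D)$. Its values at the vertices form a nearest-neighbour discrete GFF. Let $M^\eps$ be the measure that spreads the mass
\[
\eps^2e^{\gamma h(x)}R_D(x)^{\gamma^2/2}\exp\Big(\gamma X^\eps(x)-\frac{\gamma^2}2\E X^\eps(x)^2\Big)
\]
uniformly on the square centred at the vertex $x$.

On compact sets, the covariance of $X^\eps$ converges to $G_D$ off the diagonal, and it is at most $\log^+\frac1{\operatorname{dist}(x,y)\vee\eps}+C$. By Kahane's convexity inequality, the masses of compact sets under $M^\eps$ are uniformly integrable. The projections converge strongly to the identity. Shamov's approximation theorem \cite{Sha16} says that these three properties imply $M^\eps(f)\to M_{h+X_D}(f)$ in $L^1$ for continuous $f$ with compact support.

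Hence $(\phi,M)$ under $P^{h,\theta}$ is the limit in law of $(h+X^\eps,M^\eps)$ under the discrete GFF weighted by
\[
e^{-\mu M^\eps(\theta)}=\prod_x\exp\big(-a_xe^{\gamma X^\eps(x)}\big),\qquad a_x\geq0 .
\]
The moments of the averages $\phi(f)$ converge as well.

This weight is log-concave. So the marginals are log-concave, by Pr\'ekopa's theorem. Harg\'e's theorem \cite{Har04} states that a Gaussian vector weighted by a log-concave function and then centred is dominated in the convex order by the centred Gaussian vector. Both properties pass to the limit, which proves part (1).

The weight is also a product of one-site functions, and the discrete GFF is ferromagnetic. So the FKG inequality \cite{FKG71} holds on the lattice. In the limit, non-decreasing functions of the variables $\phi(f)$ and $M(f)$, with $f\geq0$, are positively correlated under $P^{h,\theta}$.

Now let $w\geq0$ be harmonic. Take a compact set $K\subset D$ whose interior contains the supports of $\theta$ and of the test functions under consideration. The balayage of $w$ on $K$ is a bounded potential $G_D\sigma$, where $\sigma$ is a positive measure on $K$, and it equals $w$ in the interior of $K$. There, $P^{h+w,\theta}$ agrees with $P^{h+G_D\sigma,\theta}$.

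By the Cameron--Martin theorem, the latter measure is $P^{h,\theta}$ weighted by $e^{\phi(\sigma)}$. Since $\sigma$ has finite energy, this weight is an $L^2$ limit of non-decreasing functions of the above type. The FKG inequality then gives part (2). \qed

\end{document}
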